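\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\eps{\varepsilon}\def\p{\partial}\def\dif{{\rm d}}
\def\mR{\mathbb R}\def\mC{\mathbb C}\def\mE{\mathbb E}\def\mP{\mathbb P}
\def\sF{\mathscr F}\def\sG{\mathscr G}
\def\cC{\mathcal C}\def\cK{\mathcal K}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cW{\mathcal W}
\def\one{\mathbf 1}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\nr}[2]{\|#1\|_{(#2)}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\par\nobreak\smallskip}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title[Calibrated local stochastic volatility models]
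{Existence, regularity and uniqueness for calibrated local stochastic volatility models without smallness conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\it Keywords: McKean--Vlasov SDEs; local stochastic volatility; Markovian projection; regularization by noise.}

\begin{abstract}
We study the McKean--Vlasov SDE of a calibrated local stochastic volatility model, in which the variance process $V_t$ is divided by $\mE[V_t|X_t]$. We construct a global weak solution for every initial law and every progressively measurable $V$ that is bounded above and away from zero. If $V$ is H\"older continuous of order $\kappa>1/4$ in conditional mean square, every solution is strong. If the correlation is not $\pm1$ and the initial value is independent with a log-Lipschitz density, the solution is strong and unique for every $\kappa>0$. No smallness is imposed on the range of $V$.
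\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $T>0$ and $\beta\in\mR$, and consider the one-dimensional diffusion
\begin{align}\label{LV}
\dif Y_t=\tfrac\beta2\sigma^2(t,Y_t)\dif t+\sigma(t,Y_t)\dif W_t,\qquad Y_0=X_0,
\end{align}
where $W$ is a Brownian motion on $(\Omega,\sF,\mP,(\sF_t)_{t\le T})$ and $X_0$ is $\sF_0$-measurable. For $\beta=-1$, this is the log-price in Dupire's local volatility model \cite{Du94}, and its time marginals encode the prices of European options. A calibrated local stochastic volatility model has the same marginals, but its variance is driven by a prescribed positive process $V$. By Gy\"ongy's theorem \cite{Gy86}, this leads to the McKean--Vlasov SDE (MVSDE)
\begin{align}\label{LSV}
\begin{split}
&\dif X_t=\beta a(t,X_t)V_t\dif t+\sqrt{2a(t,X_t)V_t}\,\dif W_t,\\
&a:=\frac{\sigma^2}{2m},\qquad m(t,x):=\mE[V_t|X_t=x].
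\end{split}
\end{align}
This equation underlies the particle calibration method of Guyon and Henry-Labord\`ere \cite{GH12}. Its analysis is difficult because $m$ is not continuous under weak convergence of the law of $(X_t,V_t)$. The results known to us are the following.
\begin{itemize}
\item[(i)] If $V$ is close to a constant, the associated PDE on a bounded domain has a short-time solution \cite{AT10}.
\item[(ii)] If $V$ is a jump process with finitely many values, and these satisfy an algebraic condition which holds when they are close together, a global weak solution exists \cite{JZ20}.
\item[(iii)] For time-homogeneous coefficients, a confining drift and an independent ergodic factor, a stationary solution exists \cite{LSZ20}.
\item[(iv)] For regular initial densities and under restrictions on the range of $V$, existence with a diffusion factor is proved in \cite{Dj22}, and strong well-posedness with a finite-valued factor in \cite{Mu24}.
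\end{itemize}
A regularized equation is treated in \cite{BBBS24}, and \cite{FJWZ25} studies a numerical scheme in a way that avoids the open problem of well-posedness. That problem is our subject:
\begin{align}\label{Q}
\text{\it Is \eqref{LSV} well posed without smallness or stationarity assumptions?}\tag{Q}
\end{align}

A \emph{weak solution} is a continuous adapted process $X$ with initial value $X_0$ which satisfies \eqref{LSV} on an extension of the given filtered space, on which all martingales remain martingales (see \cite{JM81}). The function $m$ is only required to be a Borel version of the conditional expectation for a.e.\ $t$. The solution is \emph{strong} if it is adapted to the completion of $(\sF_t)$. We always assume that
\begin{align}\label{H0}
\begin{gathered}
\sigma\in C_b^\infty([0,T]\times\mR),\qquad \inf\sigma>0,\\
V\text{ is progressively measurable with values in }\Sigma:=[\lambda_-,\lambda_+]\subset(0,\infty).
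\end{gathered}\tag{\bf H$_0$}
\end{align}
For regularity we ask that, for some $\kappa\in(0,\frac12]$, all $q<\infty$ and all $0\le s\le t\le T$,
\begin{align}\label{Hk}
\big\|\mE[|V_t-V_s|^2\,|\,\sF_s]\big\|_{L^q(\Omega)}\le C_q(t-s)^{2\kappa}.\tag{\bf H$_\kappa$}
\end{align}
For uniqueness we use the following two-factor structure.
\begin{itemize}
\item[{\bf(U)}] $W=\nu B+\sqrt{1-\nu^2}B'$ with $|\nu|<1$. Here $B$ is a Brownian motion for a filtration $(\sG_t)$ for which $V$ is progressively measurable, $B'$ is a Brownian motion, $X_0$, $B'$ and $\sG_T$ are independent, and $\sF_t$ is generated by $\sG_t$, $X_0$ and $(B'_s)_{s\le t}$. Moreover, $X_0$ has a density $\rho_0>0$ such that $\log\rho_0$ is Lipschitz.
\end{itemize}

We prove the following theorem.

\begin{theorem}\label{main}
Assume \eqref{H0}.
\begin{itemize}
\item[(i)] For every $X_0$, the MVSDE \eqref{LSV} has a weak solution on $[0,T]$.
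\item[(ii)] Under \eqref{Hk}, for every weak solution, $m$ is locally H\"older continuous on $(0,T]\times\mR$, of every order $\gamma<2\kappa$ for the parabolic distance. If $\kappa>\frac14$, every weak solution is strong.
\item[(iii)] Under {\bf(U)} and \eqref{Hk} with any $\kappa>0$, there is exactly one weak solution, and it is strong.
\end{itemize}
\end{theorem}

\begin{remark}
The ratio $\lambda_+/\lambda_-$ is arbitrary, and $V$ need not be Markovian. In (i) and (ii), $V$ may depend on $W$ in any adapted way. If $V=f(\xi)$ with $f$ Lipschitz and $\Sigma$-valued, then \eqref{Hk} holds with $\kappa=\frac12$ when $\xi$ is a finite-state Markov chain or an It\^o process whose coefficients have bounded moments of all orders. It holds with $\kappa=H$ when $\xi$ is a fractional Brownian motion of index $H\le\frac12$, so bounded rough volatility is included. In the setting of (iii), $m$ is also a Lipschitz function of the data (Theorem \ref{stab}).
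\end{remark}

\begin{remark}
The exponent $2\kappa$ in (ii) cannot be increased: if $\sigma=1$, $\beta=0$ and $V=f(W)$ with $f$ H\"older of order $2\kappa$, then $X=W$ is a solution and $m=f$. Two parts of \eqref{Q} are not settled here. For deterministic $X_0$ we obtain existence (strong if $\kappa>\frac14$) but not uniqueness. Also, $V$ must be bounded above and away from zero, and its dynamics may not depend on $X$.
\end{remark}

\head{Scaling analysis:}

On a small parabolic cylinder, $V$, $\sigma$ and the density of $X_t$ are almost constant, and the drift is negligible. After rescaling, the conditional law $\pi_{t,x}(\dif\lambda)$ of $V_t$ given $X_t=x$ formally solves
\begin{align}\label{frozen}
\p_t\pi=\p_x^2(\lambda a\pi),\qquad a\int\lambda\,\pi(\dif\lambda)={\rm const}.
\end{align}
This system is scale invariant, so the nonlinearity does not become small on small cylinders. It has, however, an algebraic structure. For $w\in\mC\setminus\Sigma$, put
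\begin{align}\label{gw}
g_w:=\int_\Sigma\frac{\lambda}{\lambda-w}\,\pi(\dif\lambda).
\end{align}
Integrating \eqref{frozen} against $w/(\lambda-w)$ gives the \emph{scalar} equation
\begin{align}\label{scalar}
\p_tg_w=\p_x^2(wag_w).
\end{align}
The flux in \eqref{frozen} is of the Langmuir type used in chromatography, and this algebra is classical for the corresponding hyperbolic system \cite{RAA70,JPP95}.

\head{Sketch of the proof of Theorem \ref{main}:}

Our passage from weak to strong solutions parallels the argument by which Hao \cite{Hao25} proved strong well-posedness for stable-driven MVSDEs with drift $K*\mu_t$. There the noise regularizes the marginal law, the law passes this regularity to the coefficient, and the gain is iterated. Once the coefficient lies in a suitable $L^2$-in-time H\"older space, the linearized SDE is pathwise unique. For \eqref{LSV} the space to be reached is $L^2_tC^{1/2}_x$.

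In \cite{Hao25} regularity is passed on by a convolution inequality. There is no convolution in \eqref{LSV}, and the regularity of $m$ comes from a Cauchy integral in $w$. For real $w>0$ and merely measurable $a$, every solution of \eqref{scalar} is close, on a small cylinder, to a multiple of one positive solution $h_w$. We show that this remains true in a complex neighborhood of $\Sigma$, with $h_w$ holomorphic in $w$. Writing $\langle\cdot\rangle$ for the average over the cylinder, we get
$$
g_w/\langle g_w\rangle\approx h_w/\langle h_w\rangle\quad\text{on a contour around }\Sigma.
$$
The left side is holomorphic outside the contour and the right side inside it. Hence both are almost independent of $w$. The left side equals $1$ at $w=0$ and $m/\langle m\rangle$ at $w=\infty$, so $m$ is almost constant on the cylinder.

This estimate gives the compactness needed for (i), and a bootstrap gives (ii). The same contour argument, applied to the difference of two solutions, gives a stability estimate. Comparing a solution with its translates then shows that $m\in L^2_tH^1_{\rm loc}$, which leads to (iii).

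\head{Structure of the paper:}

Section \ref{S2} contains the linear estimates. Section \ref{S3} recalls a criterion for pathwise uniqueness and solves \eqref{LSV} for simple processes $V$. The regularity and stability of the conditional law are proved in Section \ref{S4}, and Theorem \ref{main} is deduced in Section \ref{S5}.

\head{Conventions and notations:}

We write $A\lesssim B$ if $A\le CB$ for a constant $C$ depending only on the fixed parameters, and $A\asymp B$ if also $B\lesssim A$. For $z=(t,x)$, let $Q_r(z):=(t-r^2,t)\times(x-r,x+r)$ and $Q_r:=Q_r(0)$. The average of $f$ over $Q_r$, or over $Q_r(z)$ when a center has been fixed, is $\av fr$, and $\nr fr:=\av{|f|^2}r^{1/2}$. We denote by $\cC$ the circle in $\mC$ with diameter $[\lambda_-/4,2\lambda_+]$.

\section{Preliminaries}\label{S2}

\subsection{Cauchy integrals}

Let $\pi$ be a probability measure on $\Sigma$ with mean $m$, and define $g_w$ by \eqref{gw}. For $w\notin\Sigma$, the numbers $\lambda/(\lambda-w)$, $\lambda\in\Sigma$, lie in a sector narrower than a half-plane. Hence, uniformly in $\pi$ and locally uniformly in $w\in\mC\setminus\Sigma$,
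\begin{align}\label{gb}
|g_w|\asymp1.
\end{align}
Moreover $g_0=1$, $wg_w\to-m$ as $w\to\infty$, and $m=-\frac1{2\pi i}\oint_\cC g_w\dif w$. In particular, the quotient of two such functions is holomorphic on $\widehat\mC\setminus\Sigma$, where $\widehat\mC:=\mC\cup\{\infty\}$, and its value at $\infty$ is the quotient of the means.

\begin{lemma}\label{cauchy}
Let $\cC'\subset\{{\rm Re}\,w>0\}$ be a $C^1$ Jordan curve surrounding $\Sigma$. Let $\Phi$ be holomorphic on $\widehat\mC\setminus\Sigma$ and $\Theta$ be holomorphic on and inside $\cC'$, both with values in a Hilbert space. Then for $w$ outside $\cC'$,
\begin{align}\label{CI}
\Phi(\infty)-\Phi(w)=\frac1{2\pi i}\oint_{\cC'}\frac{\Phi(w')-\Theta(w')}{w'-w}\dif w'.
\end{align}
If $\cC'=\cC$ and $\Phi(0)=0$, then $\|\Phi\|_{L^2(\cC)}\lesssim\|\Phi-\Theta\|_{L^2(\cC)}$.
\end{lemma}

\begin{proof}
This is Cauchy's formula for the exterior domain, to which $\Theta$ contributes nothing. On $\cC$, the functions $\Phi-\Phi(\infty)$ and $\Theta-\Phi(\infty)$ have disjoint Fourier spectra, so $\|\Phi-\Phi(\infty)\|_{L^2(\cC)}\le\|\Phi-\Theta\|_{L^2(\cC)}$. Finally, \eqref{CI} at $w=0$ bounds $\Phi(\infty)$.
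\end{proof}

\subsection{An energy estimate}

Let $a$ be measurable with $\Lambda^{-1}\le a\le\Lambda$, let ${\rm Re}\,w>0$, and let $S=(s,s+\tau)\times\mR$. The form $\int wa\,\p_xU\,\overline{\p_xU'}$ is coercive. So for $U(s)\in L^2(\mR)$ and $f,k\in L^2(S)$, the equation $\p_tU=\p_x(wa\p_xU+f)+k$ has a unique solution in $C_tL^2_x\cap L^2_tH^1_x$, and
\begin{align}\label{energy}
\|\p_xU\|_{L^2(S)}\lesssim\|U(s)\|_{L^2}+\|f\|_{L^2(S)}+\sqrt\tau\|k\|_{L^2(S)}.
\end{align}
The constant is independent of $S$ and locally uniform in $w$. A Neumann series shows that the solution operator is holomorphic in $w$. When $U(s)=0$ and $k=0$, we write $\cK_wf:=\p_xU$. Thus $u=\cK_wf$ satisfies
\begin{align}\label{K}
\p_tu=\p_x^2(wau+f),\qquad\|u\|_{L^2(S)}\lesssim\|f\|_{L^2(S)}.
\end{align}

\subsection{Fokker--Planck equations with real coefficients}

Let $A\in C_b^\infty(\mR^2)$ with $\Lambda^{-1}\le A\le\Lambda$. In this subsection, constants depend only on $\Lambda$, and a solution means a real solution of $\p_tu=\p_x^2(Au)$. Distributional solutions are smooth. Let $h>0$ be the bounded solution on $[-5,0]\times\mR$ with $h(-5,\cdot)=1$.

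The next lemma belongs to the theory of normalized adjoint solutions of Bauman \cite{Ba84} and Escauriaza \cite{Es00}. We prove the version that we need. The choice of scale in Step 2 is a device from \cite{FS97}.

\begin{lemma}\label{real}
There are $\alpha_1,c>0$ such that for $r\in(0,1]$ and every solution $u$ on $Q_r$:
\begin{itemize}
\item[(i)] $\av h1\asymp1$ and $\nr hr\asymp\av hr\asymp\av h{r/2}$.
\item[(ii)] $u/h\lesssim\av{u_+}r/\av hr$ on $Q_{r/2}$, and $\osc_{Q_{\theta r}}(u/h)\lesssim\theta^{\alpha_1}\av{|u|}r/\av hr$ for $\theta\le\frac12$.
\item[(iii)] If $r=1$ and $\av{(1-u)_+}1\le c$, then $h\lesssim u$ on $Q_c$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gamma(s,y;z)$ be the transition density of the diffusion with generator $A\p_y^2$. Extended by zero after the time of $z$, the function $\Gamma_z:=\Gamma(\cdot\,;z)$ solves $\mathcal L\Gamma_z=0$ on $\mR^2\setminus\{z\}$, where $\mathcal L:=\p_s+A\p_y^2$. We use three classical facts:
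\begin{itemize}
\item the Krylov--Safonov Harnack inequality for $\mathcal L$ \cite{KS80};
\item the interior estimate $r|\p_yv|\lesssim\sup|v|$ for $\mathcal Lv=0$ on a cylinder of size $r$, valid in dimension one because $\p_yv$ solves an equation in divergence form \cite[Chapter XII]{Li96};
\item Krylov's $L^2$ estimate $\nr{\Gamma(-4r^2,0;\cdot)}r\lesssim1/r$ \cite[Chapter 2]{Kr80}.
\end{itemize}

{\bf(Step 1):} For $z\in Q_r$, let $M_r(z)$ be the maximum of $\Gamma_z$ on $\p Q_{3r/2}$. By the maximum principle, $\Gamma_z\le M_r(z)$ outside $Q_{3r/2}$. Hence $r|\p_y\Gamma_z|\lesssim M_r(z)$ outside $Q_{7r/4}$. A Harnack chain from the maximum point gives
\begin{align}\label{G1}
\Gamma_z(-4r^2,y)\gtrsim M_r(z)\quad\text{for }|y|\le r,\qquad\text{and so}\qquad\nr{M_r}r\lesssim1/r.
\end{align}
If $u$ is a solution on $Q_{2r}$, then $\p_tu_+\le\p_x^2(Au_+)$ by Kato's inequality. Test this with $\chi\Gamma_z$, where $\chi$ is a cutoff equal to $1$ on $Q_{7r/4}$ and vanishing near the parabolic boundary of $Q_{2r}$. We obtain
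\begin{align}\label{G2}
u(z)\lesssim rM_r(z)\av{u_+}{2r},\qquad z\in Q_r.
\end{align}
Next, the Dirichlet Green function of the strip $|y|<Lr$, $L\ge2$, differs from $\Gamma_z$ by at most $M_r(z)(y^2-2\Lambda s)/(Lr)^2$, by comparison. Fix $L$ large. By \eqref{G1}, every nonnegative solution on $[-4r^2,0)\times[-Lr,Lr]$ satisfies
\begin{align}\label{G3}
u(z)\gtrsim M_r(z)\int_{-r}^ru(-4r^2,y)\dif y,\qquad z\in Q_r.
\end{align}

{\bf(Step 2):} Put $N(r):=\int h(0,y)\sech(y/r)\dif y$. Since $|\sech''|\le\sech$, the logarithmic derivative of $s\mapsto\int h(s,y)\sech(y/r)\dif y$ is bounded by $\Lambda/r^2$. So this integral is comparable to $N(r)$ for $|s|\le5(r^2\wedge1)$, and $N\asymp1$ on $[\frac12,2]$.

Let $r\le R\le1$ and $s\in[-4r^2,0]$. The function $\int_{-r}^r\Gamma(\cdot\,;s,x)\dif x$ is at least $\frac12$ at the point $(s-r^2/(4\Lambda),0)$, by Chebyshev's inequality. Applying Harnack's inequality along dyadic times, we find $k=k(\Lambda)$ such that for every $L'$,
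\begin{align}\label{G4}
\int_{-r}^r\Gamma(-5R^2,y;s,x)\dif x\ge c_{L'}(r/R)^k,\qquad|y|\le L'R.
\end{align}
Choose $R\in[r,1]$ to maximize $R^{-k}N(R)$. Then $N(2R)\lesssim N(R)$ and $N(2r)\lesssim(r/R)^kN(R)$. As $\sech(y/R)\le2e^{-|y|/(2R)}\sech(y/(2R))$, the first bound gives $L'=L'(\Lambda)$ with $\int_{|y|\le L'R}h(-5R^2,y)\dif y\gtrsim N(R)$. By \eqref{G4} and the second bound,
\begin{align}\label{G5}
N(r)\le N(2r)\lesssim\int_{-r}^rh(s,x)\dif x\lesssim N(r),\qquad s\in[-4r^2,0].
\end{align}
Hence $\av hr\asymp\av h{2r}\asymp N(r)/r$. By \eqref{G2} and \eqref{G3}, $h\asymp rM_r\av hr$ on $Q_r$. With \eqref{G1} and \eqref{G2}, this proves (i) and the first part of (ii).

{\bf(Step 3):} For a nonnegative solution on $Q_{2Lr}$, \eqref{G3} now reads
\begin{align}\label{G6}
\inf_{Q_r}\frac uh\gtrsim\frac{\int_{-r}^ru(-4r^2,y)\dif y}{\int_{-r}^rh(-4r^2,y)\dif y}.
\end{align}
For a general solution, apply this to $u-h\inf(u/h)$ and to $h\sup(u/h)-u$, with the extrema taken over $Q_{2Lr}$, and add. This gives $\osc_{Q_r}(u/h)\le(1-c')\osc_{Q_{2Lr}}(u/h)$ with $c'>0$, and (ii) follows by iteration.

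For (iii), let $\eps:=\av{(1-u)_+}1$. By (ii) applied to $-u$, we have $u+C\eps h\ge0$ on $Q_{1/2}$. If $\eps$ is small, Fubini's theorem gives $r\in[\frac1{8L},\frac1{4L}]$ with $\int_{-r}^ru(-4r^2,y)\dif y\ge r$. Then \eqref{G6} gives $u+C\eps h\gtrsim h$ on $Q_r$, and the term $C\eps h$ can be absorbed.
\end{proof}

\subsection{Complex coefficients}

Let $a\in C_b^\infty(\mR^2)$ with $\Lambda^{-1}\le a\le\Lambda$ and $a=1$ for $|x|\ge2$. On $(-5,0)\times\mR$, set
$$
h_w:=1+\cK_w\big(w(a-1)\big).
$$
This function solves $\p_th_w=\p_x^2(wah_w)$ and is holomorphic in $w$. For real $w$, it is the function $h$ above with $A=wa$. Put $I:=[\lambda_-/2,\lambda_+]$. The next lemma is in the spirit of Ruelle's analyticity theorem for products of positive operators \cite{Ru79}.

\begin{lemma}\label{complex}
There are $\delta,\vartheta,\alpha\in(0,1)$ with the following property. Let $\dist(w,I)<\delta$, $\theta=\vartheta^k$ with $k\ge0$ an integer, and $H(w):=\av{h_w}\theta$. Then $H(w)\ne0$ and $\nr{h_w}\theta\lesssim|H(w)|$. Moreover, every $u\in L^2(Q_1)$ with $\p_tu=\p_x^2(wau)$ satisfies
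\begin{align}\label{C0}
|\av u\theta|\lesssim|H(w)|\nr u1,\qquad
\Big\|u-\av u\theta\frac{h_w}{H(w)}\Big\|_{(\theta)}\lesssim\theta^\alpha|H(w)|\nr u1.
\end{align}
All constants depend only on $\Lambda$ and $\lambda_\pm$.
\end{lemma}

\begin{proof}
Choose $w_0\in I$ with $|w-w_0|<\delta$, and let $h:=h_{w_0}$. For $r=\vartheta^k$, define
$$
c_k(u):=\av ur/\av hr,\qquad E_k(u):=\nr{u-c_k(u)h}r/\av hr.
$$
By \eqref{K} and Lemma \ref{real}(i), the function $u':=\cK_{w_0}((w-w_0)au\one_{Q_r})$ satisfies $\nr{u'}r\lesssim\delta(|c_k|+E_k)\av hr$. Also, $u-c_kh-u'$ solves the equation with real coefficient $w_0a$ on $Q_r$. Applying Lemma \ref{real} to its real and imaginary parts, we get
$$
E_{k+1}\le C\vartheta^{\alpha_1}E_k+C_\vartheta\delta(|c_k|+E_k),\qquad
|c_{k+1}-c_k|\le CE_k+C_\vartheta\delta(|c_k|+E_k),
$$
with $C$ independent of $\vartheta$. Put $C_1:=C+1$ and $\eta:=1/(8C_1+4)$. Choosing first $\vartheta$ and then $\delta$ small, we have
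\begin{align}\label{C1}
E_{k+1}\le\eta(E_k+|c_k|),\qquad|c_{k+1}-c_k|\le C_1E_k+\eta|c_k|.
\end{align}

Since $\nr{h_w-h}1\lesssim\delta$, we may also assume that $|c_0(h_w)|\ge\frac12$ and $E_0(h_w)\le2\eta|c_0(h_w)|$. By \eqref{C1} and induction,
\begin{align}\label{C2}
E_k(h_w)\le2\eta|c_k(h_w)|,\qquad|c_{k+1}(h_w)|\ge\tfrac34|c_k(h_w)|.
\end{align}
This proves the assertions about $H(w)$.

For a general $u$, let $b_k:=c_k(u)/c_k(h_w)$, $u_k:=u-b_kh_w$ and $e_k:=E_k(u_k)/|c_k(h_w)|$. As $c_k(u_k)=0$, \eqref{C1} gives $E_{k+1}(u_k)\le\eta E_k(u_k)$ and $|c_{k+1}(u_k)|\le C_1E_k(u_k)$. Since $b_{k+1}-b_k=c_{k+1}(u_k)/c_{k+1}(h_w)$, we deduce from \eqref{C2} that
$$
|b_{k+1}-b_k|\le\tfrac43C_1e_k,\qquad E_{k+1}(u_{k+1})\le(1+2C_1)\eta E_k(u_k)=\tfrac14E_k(u_k).
$$
Hence $e_{k+1}\le e_k/3$. Since $e_0+|b_0|\lesssim\nr u1$, this proves \eqref{C0} with $\vartheta^\alpha=\frac13$.
\end{proof}

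\section{Pathwise uniqueness and simple variance processes}\label{S3}

We begin with the linearized equation
\begin{align}\label{SDE}
\dif X_t=\beta a(t,X_t)V_t\dif t+\sqrt{2a(t,X_t)V_t}\,\dif W_t,\qquad t\in[t_0,t_1],
\end{align}
where $a$ is a given Borel function, bounded above and away from zero. The following form of the Yamada--Watanabe criterion rests on Le Gall's argument \cite{LG83}.

\begin{lemma}\label{YW}
Suppose that for all $s>t_0$ and $L>0$ there is $k\in L^1(s,t_1)$ such that $|a(t,x)-a(t,y)|^2\le k(t)|x-y|$ for $|x|,|y|\le L$ and a.e.\ $t\in(s,t_1)$. Then pathwise uniqueness holds for \eqref{SDE}, and every weak solution is strong.
\end{lemma}

\begin{proof}
Let $X,X'$ be solutions with the same initial value, and let $\phi(x):=\int_0^xe^{-\beta y}\dif y$. Then $M:=\phi(X)-\phi(X')$ is a continuous local martingale, and $\int_s^{t_1}\one_{M>0}M^{-1}\dif\langle M\rangle<\infty$ a.s.\ for $s>t_0$. By the occupation formula, the local time of $M$ at $0$ is constant on $[s,t_1]$. Letting $s\downarrow t_0$, it vanishes. So $|M|$ is a nonnegative local martingale starting at $0$, and $X=X'$. The last assertion is the Yamada--Watanabe theorem for equations with random coefficients \cite{JM81,Ku14}.
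\end{proof}

By It\^o's formula, the marginals of any weak solution of \eqref{LSV} solve
\begin{align}\label{FP}
\p_t\rho=(\p_x^2-\beta\p_x)(\tfrac12\sigma^2\rho).
\end{align}
They therefore coincide with those of \eqref{LV}. In particular, $X_t$ has a density $\rho(t,\cdot)$, which is smooth and positive on $(0,T]\times\mR$ and does not depend on $V$. Under {\bf(U)}, the Feynman--Kac formula for \eqref{FP}, written in nondivergence form, gives
\begin{align}\label{rho}
\rho(t,x)\asymp\rho_0(x),\qquad|\log\rho(t,x)-\log\rho(s,y)|\lesssim|x-y|+|t-s|^{1/2}
\end{align}
on all of $[0,T]\times\mR$.

Call $V$ \emph{simple} if, for some finite partition $(t_j)$ of $[0,T]$, it equals on $[t_j,t_{j+1})$ an $\sF_{t_j}$-measurable variable with finitely many values, and it is deterministic on the first interval. The next proof is an instance of the entropy method for cross-diffusion systems (see \cite{Ju15}).

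\begin{proposition}\label{simple}
If $V$ is simple, then \eqref{LSV} has a strong solution.
\end{proposition}

\begin{proof}
On the first interval, take $X=Y$. Suppose that $X$ has been constructed up to $s=t_j>0$. Let $\lambda_1,\dots,\lambda_n$ be the values of $V_s$, and let $\pi_i(s,x):=\mP(V_s=\lambda_i|X_s=x)$. The formula $\omega_i(\pi):=\lambda_i\pi_i/\sum_l\lambda_l\pi_l$ defines a bi-Lipschitz map of the simplex, with $\omega_i\asymp\pi_i$. We look for a simplex-valued solution on $[s,t_{j+1}]$ of
\begin{align}\label{E1}
\p_t(\rho\pi)=(\p_x^2-\beta\p_x)\big(\tfrac12\sigma^2\rho\,\omega(\pi)\big).
\end{align}
By \eqref{FP}, this is equivalent to
$$
\p_t\pi=\tfrac12\sigma^2\p_x^2\omega+b\,\p_x\omega+c(\omega-\pi),
$$
where $b:=\p_x(\sigma^2\rho)/\rho-\beta\sigma^2/2$ and $c:=\p_t\rho/\rho$ are smooth.

For $\eps>0$, put $k_\pm:=\sigma^2/(2\eps^2)\pm b/(2\eps)$. Let $L_\eps\to\infty$ so slowly that $k_\pm>0$ for $|x|\le L_\eps$. On $\eps\mathbb Z\cap[-L_\eps,L_\eps]$, consider the ODE
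$$
\dot\pi(x)=\sum_\pm k_\pm\big(\omega(x\pm\eps)-\omega(x)\big)+c\big(\omega(x)-\pi(x)\big),
$$
where terms leaving the lattice are omitted. As initial data take the cell averages of $(1-\eps)\pi_i(s,\cdot)+\eps/n$. The relation $\sum_i\pi_i=1$ is preserved, and $\dot\pi_i\ge-C_\eps\pi_i$. So the solution stays in the open simplex.

Set $\eta(\pi):=\sum_i\pi_i\log(\lambda_i\pi_i)$ and $\zeta(\omega):=\sum_i\omega_i\log\omega_i$. Since $\sum_i\dot\pi_i=0$, we have $\dot\eta=\dot\pi\cdot\log\omega$, that is,
$$
\dot\eta(x)=\sum_\pm k_\pm\Big(\zeta(x\pm\eps)-\zeta(x)-{\rm KL}\big(\omega(x\pm\eps)\,|\,\omega(x)\big)\Big)+c(\omega-\pi)\cdot\log\omega,
$$
where KL is the relative entropy. The functions $\eta$, $\zeta$ and $(\omega-\pi)\cdot\log\omega$ are bounded. Multiply by $\eps\chi(x)$ with $0\le\chi\in C_c^\infty$, sum by parts and integrate in time. By Pinsker's inequality,
$$
\int_s^{t_{j+1}}\sum_x\eps\chi(x)\Big|\frac{\pi(x+\eps)-\pi(x)}\eps\Big|^2\dif t\le C,
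$$
uniformly for small $\eps$. The ODE also shows that $\sum_x\eps\chi\pi$ is uniformly Lipschitz in time. By the Aubin--Lions argument, the interpolated solutions converge in $L^2_{\rm loc}$ along a subsequence. The limit $\pi\in L^2_tH^1_{\rm loc}$ solves \eqref{E1} with the prescribed initial value.

The function $a:=\sigma^2/(2\sum_l\lambda_l\pi_l)$ satisfies the hypothesis of Lemma \ref{YW}. For each constant value $V=\lambda_i$, \eqref{SDE} has a weak solution \cite[Section 2.6]{Kr80}, and hence a strong one. This extends $X$ to $[s,t_{j+1}]$. Both $\mP(V_s=\lambda_i,X_t\in\cdot)$ and $\rho\pi_i$ are finite nonnegative solutions of $\p_tp=(\p_x^2-\beta\p_x)(\lambda_iap)$ with the same initial value. By the superposition principle \cite{Fi08}, each is the family of marginals of a solution to the martingale problem. That problem is well posed in dimension one for bounded measurable, uniformly elliptic coefficients \cite[Exercise 7.3.3]{SV79}. So the two coincide, and $\mE[V_t|X_t=x]=\sum_i\lambda_i\pi_i(t,x)$.
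\end{proof}

\section{Regularity of the conditional law}\label{S4}

\subsection{The oscillation estimate}

The central estimate is deterministic.

\begin{theorem}\label{key}
Let $\Lambda\ge1$. There are $\alpha,C>0$ and a compact set $\cW\subset\mC\setminus\Sigma$, depending only on $\Lambda$ and $\lambda_\pm$, with the following property. Let $a:Q_1\to[\Lambda^{-1},\Lambda]$ be measurable. Let $(\pi_z)_{z\in Q_1}$ be a measurable family of probability measures on $\Sigma$, with means $m(z)$ and transforms $g_w(z)$. Suppose that for each $w\in\cW$ there are $u_w,J_w\in L^2(Q_1)$ with
\begin{align}\label{approx}
\p_tu_w=\p_x^2J_w,\qquad\nr{u_w-g_w}1+\nr{J_w-wag_w}1\le\eps.
\end{align}
Then for all $\theta\in(0,1]$ and $w\in\cC$,
\begin{align}\label{osc}
\nr{m-\av m\theta}\theta+\nr{g_w-\av{g_w}\theta}\theta\le C(\theta^\alpha+\theta^{-3/2}\eps).
\end{align}
\end{theorem}

\begin{proof}
Since $g_w$ is bounded, we may approximate $a$ in $L^2$ at the cost of an arbitrarily small increase in $\eps$. We can thus assume that $a$ is as in Lemma \ref{complex}, and that the $\delta$ of that lemma is less than $\lambda_-/4$. It suffices to treat $\theta=\vartheta^k$ with both $\theta$ and $\theta^{-3/2}\eps$ small. Let
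$$
\cC_1:=\{\dist(w,I)=\delta/2\},\qquad\cC_2:=\{\dist(w,I)=\delta/4\},\qquad w_*:=\lambda_-/2,
$$
and $\cW:=\cC_1\cup\cC_2\cup\{w_*\}$. For $w\in\cW$, the function
$$
v_w:=u_w-\cK_w\big((J_w-wau_w)\one_{Q_1}\big)
$$
solves $\p_tv_w=\p_x^2(wav_w)$ on $Q_1$, and $\nr{v_w-g_w}1\lesssim\eps$. By \eqref{gb}, applied also to the averaged measure $\av\pi\theta$,
\begin{align}\label{O1}
\nr{v_w}1\lesssim1,\qquad\nr{v_w-g_w}\theta\lesssim\theta^{-3/2}\eps,\qquad|\av{v_w}\theta|\asymp1.
\end{align}

{\bf(Step 1):} We show that $|H|\lesssim1$ on $\cC_2$, uniformly in $\theta$. By \eqref{O1} and the first inequality in \eqref{C0}, $|H|\ge c_0>0$ on $\cC_1$. Since $H$ is holomorphic and has no zeros, $\log(|H|/c_0)$ is a nonnegative harmonic function inside $\cC_1$. As $g_{w_*}\ge1$, Lemma \ref{real}(iii) applies to ${\rm Re}\,v_{w_*}$ and gives $H(w_*)\lesssim|\av{v_{w_*}}\theta|\lesssim1$. The claim follows from Harnack's inequality for harmonic functions.

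{\bf(Step 2):} Put $\Phi(w):=g_w/\av{g_w}\theta$ and $\Theta(w):=h_w/H(w)$. By Step 1, \eqref{O1} and the second inequality in \eqref{C0},
$$
\nr{\Phi(w)-\Theta(w)}\theta\lesssim\theta^\alpha+\theta^{-3/2}\eps,\qquad w\in\cC_2.
$$
By \eqref{CI}, the same bound holds for $\nr{\Phi(w)-\Phi(\infty)}\theta$ when $w\in\cC\cup\{0\}$. Since $\Phi(0)=1$ and $\Phi(\infty)=m/\av m\theta$, this proves \eqref{osc}.
\end{proof}

From now on, $X$ is a weak solution of \eqref{LSV}. For $z=(t,x)$, we write $\mE^z:=\mE[\,\cdot\,|X_t=x]$, and $\pi_z$ is the conditional law of $V_t$ given $X_t=x$. Under {\bf(U)}, we extend $\rho$, $\pi$ and $a$ to $t<0$ by $\rho_0$, ${\rm Law}(V_0)$ and $\sigma^2(0,\cdot)/(2\mE V_0)$, respectively.

\begin{lemma}\label{error}
Let $z_0=(t_0,x_0)\in(0,T]\times\mR$ and $R\le1$. Assume that either $R^2<t_0$ or {\bf(U)} holds, and that $|\log\rho-\log\rho(z_0)|\le KR$ on $Q_R(z_0)$. Put $s:=(t_0-R^2)\vee0$ and
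$$
\eps(R,z_0)^2:=R^2+\frac1{R^3\rho(z_0)}\int_s^{t_0}\mE\big[|V_t-V_s|^2;\,|X_t-x_0|\le R\big]\dif t.
$$
After rescaling $Q_R(z_0)$ to $Q_1$, \eqref{approx} holds with $\eps\lesssim_K\eps(R,z_0)$, locally uniformly in $w\in\mC\setminus\Sigma$.
\end{lemma}

\begin{proof}
Let $F:=w/(V_s-w)$ and $\hat\rho:=\rho/\rho(z_0)$. For $t>s$, set
$$
u_w:=1+\hat\rho\,\mE^zF,\qquad j_w:=\hat\rho a\,\mE^z[FV_t],\qquad J_w:=j_w-\beta\int_{x_0}^xj_w(t,y)\dif y.
$$
Since $F$ is $\sF_s$-measurable, It\^o's formula for $F\varphi(t,X_t)$ gives $\p_tu_w=\p_x^2J_w$. Moreover,
\begin{align}\label{F}
F=\frac{V_t}{V_t-w}-1+O(|V_t-V_s|),\qquad FV_t=\frac{wV_t}{V_t-w}+O(|V_t-V_s|).
\end{align}
Hence $|u_w-g_w|+|J_w-wag_w|\lesssim R+\mE^z|V_t-V_s|$, and Jensen's inequality gives the bound.

If the cylinder contains negative times, put $u_w:=1+\hat\rho\,\mE F$ there, and let $J_w$ be the constant $(wag_w)(-1,x_0)$. The errors are $O(R)$. As $X_0$ and $V_0$ are independent, $u_w$ is weakly continuous at $t=0$. So the equation holds on the whole cylinder.
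\end{proof}

\subsection{H\"older continuity}

The following lemma controls $\eps(R,z_0)$. Let $Z$ be an $\mR^d$-valued It\^o process with bounded coefficients, on a filtered space on which \eqref{Hk} holds. Put $\Xi_{s,t}:=\mE[|V_t-V_s|^2|\sF_s]$. We allow two choices of a weight $\varpi$. The first is $\varpi\equiv1$. The second is the density of $Z_0$, provided that $\log\varpi$ is Lipschitz and $Z_0$ is independent of each $\Xi_{s,t}$.

\begin{lemma}\label{local}
For $\eta\in(0,1)$, $r\in(0,1]$, $0\le t-s\le r^2$ and $y\in\mR^d$,
$$
\mE\big[|V_t-V_s|^2;\,|Z_t-y|\le r^{1-\eta}\big]\lesssim_\eta r^{4\kappa}\varpi(y)^\eta\,\mP\big(|Z_s-y|\le2r^{1-\eta}\big)^{1-\eta}+r^{10}\varpi(y).
$$
\end{lemma}

\begin{proof}
Given $Z_0$, the increments of $Z$ have Gaussian tails. With the second weight, the conditional Cauchy--Schwarz inequality therefore gives, for $\xi\ge0$ and $t\le T$,
\begin{align}\label{L1}
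\mE[\xi;\,|Z_t-y|\le2]\lesssim\varpi(y)\,\|\mE[\xi^2|Z_0]\|_\infty^{1/2}.
\end{align}
With the first weight, the left side is at most $\mE\xi$. Taking for $\xi$ the indicator of $\{|Z_t-Z_s|>r^{1-\eta}\}$, we see that this event contributes $O(r^{10}\varpi(y))$. Its complement contributes at most
$$
\mE\big[\Xi_{s,t};\,|Z_s-y|\le2r^{1-\eta}\big]\le\mE\big[\Xi_{s,t}^{1/\eta};\,|Z_s-y|\le2\big]^\eta\,\mP\big(|Z_s-y|\le2r^{1-\eta}\big)^{1-\eta}.
$$
It remains to apply \eqref{L1} and \eqref{Hk}.
\end{proof}

\begin{theorem}\label{holder}
Assume \eqref{Hk}. Then $m$ has a version that is locally H\"older continuous on $(0,T]\times\mR$, of every order $\gamma<2\kappa$ for the parabolic distance. If {\bf(U)} also holds, then $m$ and $g_w$, $w\in\cC$, are uniformly H\"older continuous on $[0,T]\times\mR$, of some order $\alpha_0>0$.
\end{theorem}

\begin{proof}
{\bf(Step 1):} Fix $0<\gamma<\gamma'<2\kappa$. Lemma \ref{local} with $Z=X$ and small $\eta$, together with the bounds on $\rho$, gives
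\begin{align}\label{B1}
\eps(R,z_0)\lesssim R^{\gamma'}
\end{align}
for small $R$. This is locally uniform in $z_0\in(0,T]\times\mR$, by the choice $\varpi\equiv1$. Under {\bf(U)} it is uniform, by the choice $\varpi=\rho_0$ and \eqref{rho}. Apply Lemma \ref{error} and Theorem \ref{key} with $\theta=R^{\gamma'/3}$. The mean oscillations of $m$ and $g_w$ on $Q_r(z_0)$, where $r=\theta R$, are then $O(r^{\alpha_0})$ for some $\alpha_0>0$. Campanato's theorem gives local H\"older continuity of order $\alpha_0$. Under {\bf(U)}, the extended $m$ and $g_w$ are constant for $t<0$, so we obtain the uniform statement.

{\bf(Step 2):} We now improve the exponent. Fix $z_0$ in a compact subset of $(0,T]\times\mR$, and let
$$
\cO(R)^2:=\oint_\cC\nr{g_w-\av{g_w}R}R^2\,|\dif w|.
$$
Since $m$ is a contour integral of $g_w$, we have $\nr{m-\av mR}R\lesssim\cO(R)$. For small $R$, rescale $Q_R(z_0)$ to $Q_1$, and put $a_0:=\av a1$ and $\Psi_w:=g_w/\av{g_w}1-1$. Then $\nr{a-a_0}1\lesssim\cO(R)+R$, and $|a-a_0|\lesssim R^{\alpha_0}$ by Step 1. By Lemma \ref{error} and \eqref{B1}, for $w\in\cC$ the function $u:=u_w/\av{g_w}1-1$ satisfies $\nr{u-\Psi_w}1\lesssim R^{\gamma'}$ and
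$$
\p_tu=\p_x^2\big(wa_0u+w(a-a_0)+e_w\big),\qquad\nr{e_w}1\lesssim R^{\alpha_0}\nr{\Psi_w}1+R^{\gamma'}.
$$
Let $\Theta_w:=\cK^0_w(w(a-a_0)\one_{Q_1})$, where $\cK^0_w$ is the operator in \eqref{K} for the constant coefficient $a_0$. Then
$$
\Psi_w=\Theta_w+y_w+e'_w,
$$
where $e'_w$ obeys the same bound as $e_w$, $\p_ty_w=wa_0\p_x^2y_w$ on $Q_1$, and $\nr{y_w}1\lesssim\nr{\Psi_w}1+\cO(R)+R^{\gamma'}$. Interior estimates for constant coefficients give $\nr{y_w-\av{y_w}\theta}\theta\lesssim\theta\nr{y_w}1$ for $\theta\le\frac12$.

The function $\Psi_w-\av{\Psi_w}\theta$ is holomorphic on $\widehat\mC\setminus\Sigma$ and vanishes at $w=0$, while $\Theta_w-\av{\Theta_w}\theta$ is holomorphic for ${\rm Re}\,w>0$. The last part of Lemma \ref{cauchy} gives
$$
\cO(\theta R)\le C(\theta+\theta^{-3/2}R^{\alpha_0})\cO(R)+C\theta^{-3/2}R^{\gamma'}.
$$
Since $\gamma<1$, we can fix $\theta$ so that the factor in front of $\cO(R)$ is at most $\theta^\gamma$ for all small $R$. Iteration gives $\cO(R)\lesssim R^\gamma$, and Campanato's theorem concludes the proof.
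\end{proof}

\subsection{Stability}

In this subsection we assume \eqref{Hk} and {\bf(U)}. Let $\mu_t$ be the conditional law of $X_t$ given $\sG_T$. By the definition of a weak solution, the conditional law of $(X_s,B'_s)_{s\le t}$ given $\sG_T$ is $\sG_t$-measurable. Also, the increments of $B'$ after time $t$ are independent of the $\sigma$-field generated by this path and $\sG_T$.

The next proof uses a freezing argument of the kind found in \cite{DF13}.

\begin{lemma}\label{square}
For a.e.\ $t$, the measure $\mu_t$ has a density $p_t$, and $\mE\,p_t(x)^2\lesssim\rho_0(x)^2$ for a.e.\ $(t,x)$.
\end{lemma}

\begin{proof}
Take two copies of $(X,B')$ that are conditionally independent given $\sG_T$. By the preceding remarks, in the joint filtration $B$ and the two copies of $B'$ form a three-dimensional Brownian motion, and $\Xi_{s,t}$ is unchanged and $\sG_s$-measurable. Thus $Z=(X^1,X^2)$ is an It\^o process with bounded drift and diffusion matrix $2V_tA(t,Z_t)$, where
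$$
A_{ii}(t,y)=a(t,y_i),\qquad A_{12}(t,y)=\nu^2\sqrt{a(t,y_1)a(t,y_2)}.
$$
The matrix $A$ is uniformly elliptic since $|\nu|<1$, and uniformly H\"older by Theorem \ref{holder}. Put $\varpi:=\rho_0\otimes\rho_0$ and
$$
M(r):=\sup_{t,y}\frac{\mP(|Z_t-y|\le r)}{r^2\varpi(y)},\qquad r\le1.
$$
By \eqref{L1}, $M(r)\lesssim r^{-2}$. It suffices to show that $M$ is bounded. Indeed, we then have $\mE\,\mu_t([x-r,x+r])^2\lesssim r^2\rho_0(x)^2$, and the lemma follows by weak compactness in $L^2$ as $r\to0$.

Fix $(t,y)$, and set $A(t,\cdot):=A(T,\cdot)$ if $t>T$. Let $\varphi(v;\cdot)$ be the centered Gaussian density with covariance $2vA(t,y)$. For $\ell>0$ with $t-\ell\in[0,T]$, put
$$
G_\ell:=\mE\,\varphi(\ell V_{t-\ell};Z_{t-\ell}-y).
$$
Let $\ell=r^2\le1$, $\ell\le\ell'\le(2\ell)\wedge t$ and $s:=t-\ell'$. Replace $V_{t-\ell}$ by $V_s$ in $G_\ell$, and then apply It\^o's formula to $\tau\mapsto\varphi((t-\tau)V_s;Z_\tau-y)$ on $[s,t-\ell]$. This gives
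$$
|G_\ell-G_{\ell'}|\lesssim r^{-2}\sup_{s\le\tau\le t-\ell}\mE\big[(|V_\tau-V_s|+r^{\alpha_0})e^{-c|Z_\tau-y|^2/r^2}\big].
$$
By \eqref{L1}, the event $|Z_\tau-y|>r^{1-\eta}$ contributes $O(r\varpi(y))$ to the right side. On its complement we use the Cauchy--Schwarz inequality, Lemma \ref{local}, and the covering bound $\mP(|Z_\tau-y|\le2r^{1-\eta})\lesssim M(r)r^{2-2\eta}\varpi(y)$. For small $\eta$, we obtain
\begin{align}\label{P1}
|G_\ell-G_{\ell'}|\lesssim r^{\kappa'}(1+M(r))\varpi(y),\qquad\kappa':=(2\kappa)\wedge\alpha_0-4\eta>0.
\end{align}
Now $r^{-2}\mP(|Z_{t-r^2}-y|\le r)\lesssim G_{r^2}$. For $r_0\le1$, we also have $G_{t\wedge r_0^2}\lesssim r_0^{-2}\varpi(y)$: use the density of $Z_0$ if $t\le r_0^2$, and \eqref{L1} otherwise. Summing \eqref{P1} over dyadic $\ell$ from $r^2$ to $t\wedge r_0^2$, we find for $r\le r_0$ that
$$
M(r)\le Cr_0^{-2}+Cr_0^{\kappa'}\Big(1+\sup_{r\le r'\le1}M(r')\Big).
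$$
This also holds trivially for $r>r_0$. Choosing $Cr_0^{\kappa'}\le\frac12$ shows that $M$ is bounded.
\end{proof}

\begin{theorem}\label{stab}
Let $X$ and $\tilde X$ be weak solutions for the data $(\sigma,X_0)$ and $(\tilde\sigma,\tilde X_0)$, with the same $V$, $B$, $(\sG_t)$ and $\nu$. Assume that both satisfy \eqref{H0}, \eqref{Hk} and {\bf(U)}, and that $\tilde\rho_0\asymp\rho_0$. Let $P_0,\tilde P_0$ be the initial distribution functions. Then
$$
\|\rho_0(m-\tilde m)\|_{L^2((0,T)\times\mR)}\lesssim D:=\|P_0-\tilde P_0\|_{L^2(\mR)}+\|\rho_0(\sigma-\tilde\sigma)\|_{L^2((0,T)\times\mR)}.
$$
The constant depends only on $T$, $\beta$ and the bounds in the hypotheses.
\end{theorem}

\begin{proof}
We may assume $D<\infty$. We write $\Delta a:=a-\tilde a$, and similarly for other quantities. Note that $\rho_0$ is bounded, so $\rho_0\in L^2$. Fix a strip $S=(s,s+\tau)\times\mR$ with $\tau\le1$, and let $\|\cdot\|_S$ be the norm of $L^2(S)$.

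{\bf(Step 1):} Let $P_t$ be the distribution function of $\mu_t$. Conditioning It\^o's formula on $\sG_T$ gives
$$
\dif P=(\p_x-\beta)(aVp)\dif t-\nu\sqrt{2aV}\,p\,\dif B.
$$
So $U:=\Delta P$ satisfies $\p_xU=\Delta p$ and
\begin{align}\label{SPDE}
\dif U=(\p_x-\beta)\big(V(a\p_xU+\tilde p\Delta a)\big)\dif t-\nu\sqrt{2V}\big(\sqrt a\,\p_xU+\tilde p\Delta\sqrt a\big)\dif B.
\end{align}
We have $U\in L^2(\Omega\times(0,T);H^1)$, by Lemma \ref{square} and the bound $\mE\|P_t-P_0\|_{L^2}^2\le\mE|X_t-X_0|$. In It\^o's formula for $\|U\|^2_{L^2}$, the leading term is $-2(1-\nu^2)\int aV|\p_xU|^2$. By Young's inequality, Lemma \ref{square} and Gronwall's lemma,
\begin{align}\label{U1}
\sup_{s\le t\le s+\tau}\mE\|U_t\|_{L^2}^2+\mE\|\Delta p\|_S^2\lesssim\cN^2,
\end{align}
where
$$
\cN:=\cN_s+\|\rho_0\Delta a\|_S<\infty,\qquad\cN_s^2:=\mE\|U_s\|_{L^2}^2.
$$
The same computation for \eqref{FP} gives $\|\Delta\rho\|_{L^2((0,T)\times\mR)}\lesssim D$.

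{\bf(Step 2):} Let $w\in\cC$, $F:=w/(V_s-w)$ and $G(t):=\mE[FU_t]$. By \eqref{SPDE} and \eqref{U1},
$$
\p_tG=(\p_x-\beta)J,\qquad J:=\mE[FV_t(a\Delta p+\tilde p\Delta a)],
$$
with $\|G(s)\|_{L^2}\lesssim\cN_s$, $\|G\|_S\lesssim\sqrt\tau\cN$ and $\|\p_xG\|_S+\|J\|_S\lesssim\cN$. We have $\mE[p_tV_t/(V_t-w)]=\rho g_w$. By \eqref{F} and the Cauchy--Schwarz inequality in $\Omega$,
$$
\p_xG=\Delta(\rho g_w)-\Delta\rho+O(\tau^\kappa\cN),\qquad J=wa\Delta(\rho g_w)+w\tilde g_w\tilde\rho\Delta a+O(\tau^\kappa\cN),
$$
where the errors are measured in $L^2(S)$. With $f:=\tilde\rho\Delta a$, this gives
\begin{align}\label{U2}
\p_xG=\rho\Delta g_w+O(\tau^\kappa\cN+D),\qquad J=wa\p_xG+w\tilde g_wf+O(\tau^\kappa\cN+D).
\end{align}

{\bf(Step 3):} Let $\eta\in(0,1)$. By Theorem \ref{holder} and \eqref{gb}, there is a smooth function $b=b_w$ with $|b-1/\tilde g_w|\le\eta$ and $|\p_tb|+|\p_xb|\le C_\eta$. Put
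$$
\mathcal E:=(\eta+\tau^\kappa+C_\eta\sqrt\tau)\cN+D.
$$
We have $\p_t(bG)=\p_x(bJ)+k$, where $k:=G\p_tb-(\p_xb+\beta b)J$ satisfies $\sqrt\tau\|k\|_S\lesssim\mathcal E$. By \eqref{U2},
$$
bJ=wa\p_x(bG)+wf+O(\mathcal E),\qquad\p_x(bG)=\Phi(w)+O(\mathcal E),\qquad\Phi(w):=\frac{\rho\Delta g_w}{\tilde g_w}.
$$
Thus \eqref{energy} yields
$$
\|\Phi(w)-\cK_w(wf)\|_S\lesssim\cN_s+\mathcal E,\qquad w\in\cC.
$$
The function $\cK_w(wf)$ is holomorphic for ${\rm Re}\,w>0$. The function $\Phi$ is holomorphic on $\widehat\mC\setminus\Sigma$, with $\Phi(0)=0$ and $\Phi(\infty)=\rho\Delta m/\tilde m$. By \eqref{CI},
$$
\|\rho_0\Delta m\|_S\lesssim\cN_s+\mathcal E.
$$
Since $|\Delta a|\lesssim|\Delta m|+|\Delta\sigma|$, we get $\cN\lesssim\cN_s+\mathcal E$. Choose first $\eta$ and then $\tau$ small, independently of $s$. Then $\cN+\|\rho_0\Delta m\|_S\lesssim\cN_s+D$, and $\cN_{s+\tau}\lesssim\cN_s+D$ by \eqref{U1}. As $\cN_0\le D$, finitely many strips give the result.
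\end{proof}

\section{Proof of Theorem \ref{main}}\label{S5}

(i) Choose simple $\Sigma$-valued processes $V^n\to V$ in $L^2([0,T]\times\Omega)$. Let $X^n$ be the solutions given by Proposition \ref{simple}, with coefficients $m_n$ and $a_n$. They all have the same marginal density $\rho$.

We first show that $(m_n)$ is relatively compact in $L^2_{\rm loc}((0,T)\times\mR)$. Let $K$ and $K'$ be compact subsets of $(0,T)\times\mR$, with $K$ in the interior of $K'$. By Fubini's theorem, the quantities $\eps_n$ of Lemma \ref{error} satisfy, for small $R$,
$$
\int_{K'}\eps_n(R,z_0)^2\dif z_0\lesssim\psi(R):=R^2+\sup_n\sup_{\tau\le R^2}\int_0^{T-\tau}\mE|V^n_{s+\tau}-V^n_s|^2\dif s.
$$
Since $(V^n)$ converges in $L^2$, $\psi(R)\to0$ as $R\to0$. For $r=\theta R$, let $m_n^r(z)$ be obtained by averaging the mean of $m_n$ on $Q_r(z_0)$ over all $z_0$ with $z\in Q_r(z_0)$. By Jensen's inequality and Theorem \ref{key},
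$$
\sup_n\|m_n-m_n^r\|_{L^2(K)}^2\lesssim\theta^{2\alpha}+\theta^{-3}\psi(R).
$$
The right side is made arbitrarily small by choosing $\theta$ and then $R$. For fixed $r$, the functions $m_n^r$ are uniformly bounded and uniformly Lipschitz. This proves the compactness. Along a subsequence, $m_n\to m$ and $a_n\to a:=\sigma^2/(2m)$ in $L^2(\rho\,\dif x\dif t)$.

The laws of $X^n$ are tight on $C([0,T])$. Along a further subsequence, $X^n$ converges stably to a process $X$ on $\Omega\times C([0,T])$ (see \cite{JM81}). This means that $\mE\,\Upsilon(\omega,X^n)\to\mE\,\Upsilon(\omega,X)$ for every bounded measurable $\Upsilon$ that is continuous in the path. Since each $X^n$ is adapted, the conditional law of $(X_s)_{s\le t}$ given $\sF$ is $\sF_t$-measurable. So martingales are preserved by this extension. The marginal density of $X$ is again $\rho$.

To identify the equation, approximate $a$ in $L^2(\rho\,\dif x\dif t)$ by a positive bounded Lipschitz function $a'$, and $V$ by a simple process $V'$. In the equation of $X^n$, replace $(a_n,V^n)$ by $(a',V')$, and then replace both integrals by Riemann sums. As the marginals are fixed, the error is small in $L^2(\Omega)$, uniformly for large $n$. The same is true of the integrals formed with $(a,V,X)$. The Riemann sums are continuous in the path, so stable convergence shows that $X$ solves \eqref{SDE} on $[0,T]$. Finally, for bounded continuous $\varphi$,
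$$
\mE\int_0^TV_t\varphi(t,X_t)\dif t=\lim_n\mE\int_0^TV^n_t\varphi(t,X^n_t)\dif t=\lim_n\iint m_n\varphi\rho=\iint m\varphi\rho.
$$
Hence $m(t,x)=\mE[V_t|X_t=x]$ a.e., and $X$ is a weak solution of \eqref{LSV}.

\smallskip

(ii) The regularity of $m$ is Theorem \ref{holder}. Passing to the continuous version does not change the equation, because $X_t$ has a density. If $\kappa>\frac14$, we may take $\gamma=\frac12$, and Lemma \ref{YW} shows that $X$ is strong.

\smallskip

(iii) Let $X$ be a weak solution and let $|y|\le1$. Then $X-y$ is a weak solution for the data $\sigma(t,\cdot+y)$ and $X_0-y$, with conditional expectation $m(t,\cdot+y)$. For this pair of solutions, $D\lesssim|y|$. Theorem \ref{stab} gives
$$
\|\rho_0(m-m(\cdot,\cdot+y))\|_{L^2((0,T)\times\mR)}\lesssim|y|,
$$
and therefore
$$
a\in L^2(0,T;H^1_{\rm loc})\subset L^2(0,T;C^{1/2}_{\rm loc}).
$$
By Lemma \ref{YW}, $X$ is strong. By Theorem \ref{stab} with $D=0$, any two solutions have the same coefficient $a$. They are then strong solutions of the same equation \eqref{SDE}, and they coincide by Lemma \ref{YW}. Existence was proved in (i). \qed

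\begin{thebibliography}{99}

\bibitem{AT10} F. Abergel and R. Tachet, A nonlinear partial integro-differential equation from mathematical finance. {\it Discrete Contin. Dyn. Syst.} {\bf27} (2010).

\bibitem{Ba84} P. Bauman, Positive solutions of elliptic equations in nondivergence form and their adjoints. {\it Ark. Mat.} {\bf22} (1984).

\bibitem{BBBS24} C. Bayer, D. Belomestny, O. Butkovsky and J. Schoenmakers, A reproducing kernel Hilbert space approach to singular local stochastic volatility McKean--Vlasov models. {\it Finance Stoch.} {\bf28} (2024).

\bibitem{DF13} A. Debussche and N. Fournier, Existence of densities for stable-like driven SDE's with H\"older continuous coefficients. {\it J. Funct. Anal.} {\bf264} (2013).

\bibitem{Dj22} M. F. Djete, Non-regular McKean--Vlasov equations and calibration problem in local stochastic volatility models. arXiv preprint (2022).

\bibitem{Du94} B. Dupire, Pricing with a smile. {\it Risk} {\bf7} (1994).

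\bibitem{Es00} L. Escauriaza, Bounds for the fundamental solution of elliptic and parabolic equations in nondivergence form. {\it Comm. Partial Differential Equations} {\bf25} (2000).

\bibitem{FS97} E. B. Fabes and M. V. Safonov, Behavior near the boundary of positive solutions of second order parabolic equations. {\it J. Fourier Anal. Appl.} {\bf3} (1997).

\bibitem{Fi08} A. Figalli, Existence and uniqueness of martingale solutions for SDEs with rough or degenerate coefficients. {\it J. Funct. Anal.} {\bf254} (2008).

\bibitem{FJWZ25} P. K. Friz, B. Jourdain, T. Wagenhofer and A. Zhou, On the weak error for local stochastic volatility models. arXiv preprint (2025).

\bibitem{GH12} J. Guyon and P. Henry-Labord\`ere, Being particular about calibration. {\it Risk} {\bf25} (2012).

\bibitem{Gy86} I. Gy\"ongy, Mimicking the one-dimensional marginal distributions of processes having an It\^o differential. {\it Probab. Theory Relat. Fields} {\bf71} (1986).

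\bibitem{Hao25} Z. Hao, Strong and weak well-posedness of McKean--Vlasov SDEs driven by $\alpha$-stable processes under unified condition. arXiv preprint (August 2025).

\bibitem{JM81} J. Jacod and J. M\'emin, Weak and strong solutions of stochastic differential equations: existence and stability. In {\it Stochastic Integrals}, Lecture Notes in Math. 851, Springer, 1981.

\bibitem{JPP95} F. James, Y.-J. Peng and B. Perthame, Kinetic formulation for chromatography and some other hyperbolic systems. {\it J. Math. Pures Appl.} {\bf74} (1995).

\bibitem{JZ20} B. Jourdain and A. Zhou, Existence of a calibrated regime switching local volatility model. {\it Math. Finance} {\bf30} (2020).

\bibitem{Ju15} A. J\"ungel, The boundedness-by-entropy method for cross-diffusion systems. {\it Nonlinearity} {\bf28} (2015).

\bibitem{Kr80} N. V. Krylov, {\it Controlled Diffusion Processes}. Springer, 1980.

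\bibitem{KS80} N. V. Krylov and M. V. Safonov, A certain property of solutions of parabolic equations with measurable coefficients. {\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf44} (1980).

\bibitem{Ku14} T. G. Kurtz, Weak and strong solutions of general stochastic models. {\it Electron. Commun. Probab.} {\bf19} (2014).

\bibitem{LSZ20} D. Lacker, M. Shkolnikov and J. Zhang, Inverting the Markovian projection, with an application to local stochastic volatility models. {\it Ann. Probab.} {\bf48} (2020).

\bibitem{LG83} J.-F. Le Gall, Applications du temps local aux \'equations diff\'erentielles stochastiques unidimensionnelles. In {\it S\'eminaire de Probabilit\'es XVII}, Lecture Notes in Math. 986, Springer, 1983.

\bibitem{Li96} G. M. Lieberman, {\it Second Order Parabolic Differential Equations}. World Scientific, 1996.

\bibitem{Mu24} S. Mustapha, Strong existence and uniqueness of a calibrated local stochastic volatility model. arXiv preprint (2024).

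\bibitem{RAA70} H.-K. Rhee, R. Aris and N. R. Amundson, On the theory of multicomponent chromatography. {\it Philos. Trans. Roy. Soc. London Ser. A} {\bf267} (1970).

\bibitem{Ru79} D. Ruelle, Analyticity properties of the characteristic exponents of random matrix products. {\it Adv. Math.} {\bf32} (1979).

\bibitem{SV79} D. W. Stroock and S. R. S. Varadhan, {\it Multidimensional Diffusion Processes}. Springer, 1979.

\end{thebibliography}

\end{document}
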